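\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bk}{\Bbbk}
\newcommand{\fR}{\mathfrak{R}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\Wf}{W_{\mathrm{f}}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\Inv}{\mathrm{Inv}}
\newcommand{\rL}{\mathrm{L}}
\newcommand{\rR}{\mathrm{R}}
\newcommand{\rLR}{\mathrm{LR}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\title[Finiteness of cells with unequal parameters]{Finiteness of cells in affine Weyl groups\\ with unequal parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}

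\begin{document}

\begin{abstract}
We prove that an affine Weyl group has finitely many Kazhdan--Lusztig left cells for every choice of parameters, as conjectured by Lusztig. More precisely, there is one finite hyperplane arrangement whose regions refine the cells for all parameters at once. Hence only finitely many cell decompositions occur as the parameters vary, and the reduced words of each cell form a regular language. The proof adapts to Hecke algebras the way Wakimoto sheaves act as translations in the theory of semiinfinite sheaves, and requires no positivity.
\end{abstract}

\maketitle

\section{Introduction}

This paper studies the Kazhdan--Lusztig cells of affine Weyl groups for arbitrary parameters, by means of a technique that comes from the theory of semiinfinite sheaves on affine flag varieties.

\subsection{Equal parameters vs.~unequal parameters}
\label{ss:intro-parameters}

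Let $(W,S)$ be an irreducible affine Weyl group. A \emph{weight function} is a map $\varphi$ from $S$ to a totally ordered abelian group which takes equal values on conjugate simple reflections. Extending the construction of~\cite{kl}, Lusztig~\cite{lusztig-left,lusztig-book} attaches to $\varphi$ a Hecke algebra with a canonical basis, and deduces from it partitions of $W$ into left, right and two-sided cells. Nonconstant weight functions occur in the representation theory of nonsplit $p$-adic groups, and in that of split groups outside the principal block.

When $\varphi$ is constant, the number of left cells is finite by a theorem of Lusztig~\cite{lusztig-cells2}. The proof depends on positivity properties of the canonical basis, which come from perverse sheaves and are false for general $\varphi$. As a replacement for positivity, Lusztig has proposed a list of conjectures, called P1--P15~\cite[Chap.~14]{lusztig-book}, and shown that they imply finiteness~\cite[Theorem~18.2]{lusztig-book}. He has also proved them in some cases of geometric origin, namely the quasi-split ones~\cite[Chap.~16]{lusztig-book}.

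The conjecture that the number of left cells is finite for \emph{every} weight function has been settled in small rank. Type $\widetilde{A}_1$ is treated in~\cite{lusztig-book}. Types $\widetilde{G}_2$ and $\widetilde{C}_2$ were treated by Guilhot~\cite{guilhot-determination,guilhot-rank2} through an explicit determination of the cells, and in these types P1--P15 were later proved by Guilhot--Parkinson~\cite{gp-G2,gp-C2}. In arbitrary rank one understands some individual cells, in particular the lowest two-sided cell~\cite{bremke,guilhot-lowest}. To our knowledge the conjecture has remained open in all the other types that admit unequal parameters, that is, in types $\widetilde{B}_n$ and $\widetilde{C}_n$ with $n \geq 3$ and in type $\widetilde{F}_4$.

\subsection{Cells and Shi arrangements}
\label{ss:intro-results}

Write $W = \Wf \ltimes \bY$, where $\Wf$ is the Weyl group and $\bY$ the coroot lattice of a root system $\fR$, of rank $r$ and Coxeter number $h$. Let $A_0$ be the fundamental alcove. For $M \geq 1$, the \emph{extended Shi arrangement} $\cS_M$ consists of the hyperplanes on which some positive root takes one of the values $1-M, \dots, M$. Our main result is the following.

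\begin{thm}
\label{thm:shi}
There exists an integer $M \geq 1$, depending only on $\fR$, with the following property. For every weight function $\varphi$, two elements $x,y \in W$ such that the alcoves $xA_0$ and $yA_0$ lie in the same region of $\cS_M$ belong to the same right cell.
\end{thm}

Left cells are the inverses of right cells, so there is a parallel statement for left cells. We impose no sign condition on the values of $\varphi$.

\begin{cor}
\label{cor:main}
Let $M$ be as in Theorem~\ref{thm:shi}.
\begin{enumerate}
\item
\label{it:main-finite}
For every weight function, $W$ has at most $(Mh+1)^r$ left cells. The same bound holds for right cells and for two-sided cells.
\item
\label{it:main-partitions}
As $\varphi$ runs over all weight functions, only finitely many partitions of $W$ into left (resp.~right, resp.~two-sided) cells occur.
\item
\label{it:main-regular}
For every weight function and every left, right or two-sided cell, the reduced words of the elements of this cell form a regular language.
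\end{enumerate}
\end{cor}

Part~\eqref{it:main-finite} is the conjecture discussed in~\S\ref{ss:intro-parameters}. Part~\eqref{it:main-partitions} is predicted by Bonnaf\'e's semicontinuity conjecture~\cite{bonnafe-semicontinuity}, and is due to Guilhot in rank~$2$. It does not follow formally from~\eqref{it:main-finite}, because the canonical basis is infinite. For equal parameters, the description of cells as finite unions of polyhedra is due to Du~\cite{du}. Gunnells~\cite{gunnells} deduced~\eqref{it:main-regular} from it in that case, thereby confirming a conjecture of Casselman for affine Weyl groups.

Theorem~\ref{thm:shi} will be derived from a periodicity property. Let $\alpha_1, \dots, \alpha_r$ be the simple roots, and let $\lambda_i$ be the smallest positive multiple of the $i$-th fundamental coweight that lies in $\bY$. For $\nu \in \bY$ we write $t_\nu \in W$ for the translation by $\nu$.

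\begin{thm}
\label{thm:translation}
There exists an integer $N \geq 1$, depending only on $\fR$, with the following property. Let $\varphi$ be any weight function, let $u,u' \in \Wf$, and let $\mu \in \bY$ be dominant. If $\la \mu, \alpha_i \ra \geq N$, then the elements
\[
u \, t_\mu \, u' \quad \text{and} \quad u \, t_{\mu + \lambda_i} \, u'
\]
belong to the same left cell and to the same right cell.
\end{thm}

\begin{rmk}
\begin{enumerate}
\item
For a product of Coxeter groups, cells are products of cells. Hence finiteness holds for every Coxeter group of finite rank whose irreducible components are finite or affine.
\item
The proof gives explicit values for $N$ and $M$. They are large, and we have not tried to improve them.
\item
We do not prove P1--P15. Nor do we prove the whole of Bonnaf\'e's conjecture, which also predicts that the cells are constant on the facets of a finite rational arrangement in the space of parameters, and describes how they merge on its walls.
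\end{enumerate}
\end{rmk}

\subsection{Wakimoto sheaves and translations}
\label{ss:intro-strategy}

Our method is modelled on the work of Achar--Dhillon--Riche~\cite{adr} on semiinfinite sheaves, which builds on constructions of Raskin~\cite{raskin} and Gaitsgory~\cite{gaitsgory}. (A parabolic version of this theory is developed by Riche--Situ in~\cite{rs}.) Three features of~\cite{adr} matter here.
\begin{enumerate}
\item
Convolution with Wakimoto sheaves moves objects far into a chamber, and in the semiinfinite limit it becomes an invertible translation~\cite[\S 2.8, \S 5.3]{adr}.
\item
On a bounded part of the stratification, the limit is already reached at a finite stage~\cite[\S 8.2]{adr}.
\item
Central sheaves are assembled from Wakimoto sheaves, which ties the translations to the action of the center~\cite[\S 6.7]{adr}.
\end{enumerate}

We have no sheaves at our disposal for arbitrary parameters, but each of these features has a counterpart in the Hecke algebra. Let $\pi$ be the map $u t_\mu u' \mapsto u t_{\mu+\lambda_i} u'$. It is clear that $\pi(x)$ lies below $x$ in the left preorder, and the problem is to come back. On the standard basis, $\pi$ acts by multiplication by a conjugate of a Wakimoto element. This element satisfies a polynomial equation with central coefficients and constant term~$1$, which gives a relation
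\[
T_x + z_1 T_{\pi(x)} + \dots + z_n T_{\pi^n(x)} = 0
\]
whose coefficients $z_k$ do not depend on $x$. Far from the $i$-th wall, the top part of the canonical basis commutes with $\pi$. The same relation therefore holds for the canonical basis, up to terms of length less than $\ell(x)$. This forces the canonical basis element $C_x$ to occur in one of the products $z_k C_{\pi^k(x)}$ with $k \geq 1$, and provides the way back.

The stabilization of Kazhdan--Lusztig polynomials under translations is not a new phenomenon. For equal parameters it underlies Lusztig's generic polynomials~\cite{lusztig-generic} and periodic $W$-graphs~\cite{lusztig-periodic}. For unequal parameters, a theorem of this kind is proved by Guilhot in~\cite{guilhot-determination}, where it is combined with computer calculations to treat type $\widetilde{G}_2$. We include a proof of the version we need, because our bounds must be uniform in $\varphi$ and in the other coordinates of $\mu$. The new step is to combine stabilization with the central relation above, which removes the need to compute any polynomial.

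\subsection{Contents}

Section~\ref{sec:prelim} collects the facts we need about alcoves, Hecke algebras and Wakimoto elements. In Section~\ref{sec:pi} we study the map $\pi$ and prove the relation for the standard basis. Section~\ref{sec:stab} contains the stabilization results, and Section~\ref{sec:proof} the proof of Theorem~\ref{thm:translation}. In Section~\ref{sec:consequences} we deduce Theorem~\ref{thm:shi} and Corollary~\ref{cor:main}, and give an application to simple modules.

\section{Affine Weyl groups and Hecke algebras}
\label{sec:prelim}

\subsection{Alcoves}
\label{ss:alcoves}

Let $V$ be a real vector space of dimension $r$, and let $\fR \subset V^*$ be a reduced irreducible root system of rank $r$. We fix a positive system $\fR_+$, with simple roots $\alpha_1, \dots, \alpha_r$, highest root $\alpha_\circ$ and sum $2\rho$. The Coxeter number is denoted by $h$, so that $\alpha_\circ$ has height $h-1$. Let $\bY \subset V$ be the coroot lattice, and let $W = \Wf \ltimes \bY$ act on $V$ by affine transformations. For $\alpha \in \fR_+$ and $k \in \Z$ we set
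\[
H_{\alpha,k} = \{p \in V \mid \la p, \alpha \ra = k\},
\]
and we let $A_0$ be the alcove defined by $0 < \la p, \alpha \ra < 1$ for all $\alpha \in \fR_+$. The set $S$ of reflections in the walls of $A_0$ consists of the simple reflections of $\Wf$ and of $s_0 = t_{\alpha_\circ^\vee} s_{\alpha_\circ}$. Every irreducible affine Weyl group $(W,S)$ is obtained in this way. We denote by $\ell$ the length function and by $\leq$ the Bruhat order.

For $x \in W$, let $\Inv(x)$ be the set of hyperplanes $H_{\alpha,k}$ that separate $A_0$ from $xA_0$. The following facts are standard, see~\cite[Chap.~4--5]{humphreys}:
\begin{itemize}
\item
$\ell(x) = |\Inv(x)|$;
\item
if $\sigma$ is the reflection in $H_{\alpha,k}$, then $\sigma x < x$ iff $H_{\alpha,k} \in \Inv(x)$;
\item
$\ell(x) = \ell(y) + \ell(y^{-1}x)$ iff $\Inv(y) \subset \Inv(x)$.
\end{itemize}

For $\alpha \in \fR_+$, let $k_\alpha(x)$ be the integer $k$ such that $k < \la p, \alpha \ra < k+1$ for $p \in xA_0$. Then $H_{\alpha,k}$ belongs to $\Inv(x)$ iff $0 < k \leq k_\alpha(x)$ or $k_\alpha(x) < k \leq 0$. For $x \in W$ and $\nu \in \bY$ we therefore have
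\begin{equation}
\label{eqn:length}
\ell(x) = \sum_{\alpha \in \fR_+} |k_\alpha(x)|, \qquad k_\alpha(t_\nu x) = k_\alpha(x) + \la \nu, \alpha \ra.
\end{equation}
In particular $\ell(t_\nu) = \sum_{\alpha \in \fR_+} |\la \nu, \alpha \ra|$ only depends on the $\Wf$-orbit of $\nu$. Since $x(0) \in \bY$ is a vertex of $xA_0$, we also have
\begin{equation}
\label{eqn:k-vertex}
\la x(0), \alpha \ra - 1 \leq k_\alpha(x) \leq \la x(0), \alpha \ra.
\end{equation}
We denote by $\mu(x)$ the dominant element in the $\Wf$-orbit of $x(0)$. Thus $x \in \Wf t_{\mu(x)} \Wf$.

\begin{lem}
\label{lem:bruhat}
If $y \leq x$, then for any $i$ we have
\[
\la \mu(x), \alpha_i \ra - \la \mu(y), \alpha_i \ra \leq \ell(x) - \ell(y) + 2|\fR_+|.
\]
\end{lem}

\begin{proof}
We first check that $\mu(x) - \mu(y) = \sum_j c_j \alpha_j^\vee$ with all $c_j \geq 0$. By transitivity we may assume that $y = \sigma x$, where $\sigma$ is the reflection in some $H_{\alpha,k} \in \Inv(x)$. Then $k$ lies weakly between $0$ and $\la x(0), \alpha \ra$, so the point
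\[
y(0) = x(0) - (\la x(0), \alpha \ra - k) \alpha^\vee
\]
lies on the segment joining $x(0)$ to $s_\alpha(x(0))$. Hence $\mu(y)$ is in the convex hull of $\Wf \cdot \mu(x)$, which implies the assertion.

It follows that
\[
\la \mu(x) - \mu(y), \alpha_i \ra \leq 2c_i \leq 2 \sum_j c_j = \la \mu(x) - \mu(y), 2\rho \ra.
\]
By~\eqref{eqn:length} and~\eqref{eqn:k-vertex}, for any $w \in W$ the integers $\ell(w)$ and $\la \mu(w), 2\rho \ra$ differ by at most $|\fR_+|$. The lemma follows.
\end{proof}

\subsection{The Kazhdan--Lusztig basis}
\label{ss:KL}

Let $\Gamma$ be a totally ordered abelian group and $\varphi : S \to \Gamma$ a weight function. Let $\cA$ be the group ring $\Z[\Gamma]$, with basis $(v^\gamma : \gamma \in \Gamma)$, and let $\cA_{<0}$ be the span of the $v^\gamma$ with $\gamma < 0$. For $s \in S$ we set $\xi_s = v^{\varphi(s)} - v^{-\varphi(s)}$. The Hecke algebra $\cH$ is the $\cA$-algebra with basis $(T_x : x \in W)$ and multiplication determined by
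\[
T_x T_y = T_{xy} \quad \text{if $\ell(xy) = \ell(x) + \ell(y)$,} \qquad T_s^2 = 1 + \xi_s T_s \quad \text{for $s \in S$.}
\]
For $a \in \Z$, we denote by $\cH_{\leq a}$, resp.~$\cH_{<a}$, the span of the $T_x$ with $\ell(x) \leq a$, resp.~$\ell(x) < a$. We have $\cH_{\leq a} \cdot \cH_{\leq b} \subset \cH_{\leq a+b}$, and $T_x^{-1} \in \cH_{\leq \ell(x)}$.

The bar involution is the ring automorphism of $\cH$ that sends $v^\gamma$ to $v^{-\gamma}$ and $T_s$ to $T_s^{-1} = T_s - \xi_s$. Write
\[
\overline{T_x} = \sum_{y \in W} r_{y,x} T_y.
\]
Then $r_{x,x} = 1$, and $r_{y,x} = 0$ unless $y \leq x$. If $s \in S$ and $sx < x$, the equality $\overline{T_x} = (T_s - \xi_s) \overline{T_{sx}}$ gives
\begin{equation}
\label{eqn:r-recursion}
r_{y,x} =
\begin{cases}
r_{sy,sx} & \text{if $sy < y$;} \\
r_{sy,sx} - \xi_s \, r_{y,sx} & \text{if $sy > y$.}
\end{cases}
\end{equation}

For any $x \in W$ there exists a unique bar-invariant element
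\[
C_x = \sum_{y \leq x} p_{y,x} T_y
\]
such that $p_{x,x} = 1$ and $p_{y,x} \in \cA_{<0}$ for $y \neq x$; see~\cite{lusztig-left}, \cite[Theorem~5.2]{lusztig-book} or~\cite{bonnafe-book}. We set $p_{y,x} = 0$ if $y \not\leq x$. The elements $C_x$ form a basis of $\cH$, and those with $\ell(x) < a$ form a basis of $\cH_{<a}$. Bar invariance amounts to the equalities
\begin{equation}
\label{eqn:p-recursion}
p_{y,x} - \overline{p_{y,x}} = \sum_{\ell(w) > \ell(y)} r_{y,w} \, \overline{p_{w,x}}.
\end{equation}
For $y \neq x$ the left-hand side determines $p_{y,x}$, since this element belongs to $\cA_{<0}$.

\subsection{Cells}
\label{ss:cells}

We say that $C_y$ \emph{occurs} in an element of $\cH$ if it has a nonzero coefficient in the expansion of this element in the Kazhdan--Lusztig basis. The preorder $\leq_\rL$ is generated by the relations $y \leq_\rL x$ whenever $C_y$ occurs in $g C_x$ for some $g \in \cH$. One defines $\leq_\rR$ in the same way with $C_x g$, and $\leq_\rLR$ is the preorder generated by $\leq_\rL$ and $\leq_\rR$. The associated equivalence relations are denoted by $\sim_\rL$, $\sim_\rR$, $\sim_\rLR$, and their classes are the left, right and two-sided cells. The $\cA$-linear anti-automorphism $T_x \mapsto T_{x^{-1}}$ sends $C_x$ to $C_{x^{-1}}$, so that $x \sim_\rL y$ iff $x^{-1} \sim_\rR y^{-1}$.

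\begin{lem}
\label{lem:weak}
If $\ell(xy) = \ell(x) + \ell(y)$, then $xy \leq_\rL y$ and $xy \leq_\rR x$.
\end{lem}

\begin{proof}
Both $T_x C_y$ and $C_x T_y$ belong to $C_{xy} + \cH_{<\ell(xy)}$.
\end{proof}

\subsection{Wakimoto elements}
\label{ss:wakimoto}

The length of $t_\nu$ is additive in $\nu$ on the dominant cone. Hence there is a unique group homomorphism
\[
\bY \to \cH^\times, \qquad \nu \mapsto \theta_\nu,
\]
such that $\theta_\nu = T_{t_\nu}$ when $\nu$ is dominant. These are the elements of the Bernstein presentation. In the equal parameter case they correspond to the Wakimoto sheaves of~\cite[\S 4.4]{adr}.

We will use Bernstein's theorem in the following form: \emph{for any $\Wf$-orbit $O \subset \bY$, the element $\sum_{\nu \in O} \theta_\nu$ is central in $\cH$}. When $\varphi$ takes positive integer values, this is~\cite[Proposition~3.11]{lusztig-affine}. (The two possible sign conventions for dominance are exchanged by $T_x \mapsto T_{x^{-1}}$.) The general case follows by specialization. Indeed, the coefficients of the commutator of $\sum_{\nu \in O} \theta_\nu$ with $T_s$ are universal Laurent polynomials in the parameters $v^{\varphi(s')}$, one for each conjugacy class of simple reflections. They vanish for all positive integer weight functions, hence identically.

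\begin{lem}
\label{lem:conjugate}
If $\nu, \nu' \in \bY$ are in the same $\Wf$-orbit, then $T_{t_\nu}$ and $T_{t_{\nu'}}$ are conjugate under $\cH^\times$.
\end{lem}

\begin{proof}
We may assume that $\nu' = s(\nu)$ for a simple reflection $s$ of $\Wf$. Set $w = s t_\nu = t_{\nu'} s$, and recall that $\ell(t_\nu) = \ell(t_{\nu'})$. If $\ell(w) > \ell(t_\nu)$, then $T_s T_{t_\nu} = T_w = T_{t_{\nu'}} T_s$. Otherwise we have $T_{t_\nu} = T_s T_w$ and $T_{t_{\nu'}} = T_w T_s$.
\end{proof}

\begin{prop}
\label{prop:integral}
Let $\lambda \in \bY$ be dominant, and set $n = |\Wf \cdot \lambda|$. There exists an integer $R \geq 0$, depending only on $\fR$ and $\lambda$, such that for any weight function there are central elements $z_0, \dots, z_n \in \cH_{\leq R}$ which satisfy $z_0 = 1$ and
\[
\sum_{k=0}^n z_k \, (T_{t_\nu})^k = 0 \qquad \text{for all $\nu \in \Wf \cdot \lambda$.}
\]
\end{prop}

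\begin{proof}
Define the $z_k$ by
\[
\sum_{k=0}^n z_k X^k = \prod_{\nu \in \Wf \cdot \lambda} (1 - \theta_{-\nu} X).
\]
Each $z_k$ is an integral linear combination of orbit sums, and so is central. The polynomial vanishes at $X = \theta_\lambda = T_{t_\lambda}$. Since its coefficients are central, it vanishes at every conjugate of $T_{t_\lambda}$, and in particular at each $T_{t_\nu}$ by Lemma~\ref{lem:conjugate}.

Choose a dominant $\eta \in \bY$ such that $\eta - \nu$ is dominant for all $\nu \in \Wf \cdot \lambda$. For such $\nu$, the element $\theta_{-\nu} = T_{t_{\eta - \nu}} T_{t_\eta}^{-1}$ belongs to $\cH_{\leq 2\ell(t_\eta) + \ell(t_\lambda)}$. We can therefore take $R = n (2\ell(t_\eta) + \ell(t_\lambda))$.
\end{proof}

\section{Translation in a fundamental direction}
\label{sec:pi}

\subsection{Definition}
\label{ss:pi-def}

Until the end of Section~\ref{sec:proof} we fix an index $i \in \{1, \dots, r\}$. With $\lambda_i$ as in~\S\ref{ss:intro-results}, we set
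\[
\lambda = \lambda_i, \qquad m = \la \lambda, \alpha_i \ra \geq 1, \qquad l = \ell(t_\lambda).
\]
The stabilizer $W_\lambda$ of $\lambda$ in $\Wf$ is generated by the reflections $s_{\alpha_j}$ with $j \neq i$. The roots $\beta$ such that $\la \lambda, \beta \ra > 0$ are the positive roots in which $\alpha_i$ appears, and $W_\lambda$ permutes them.

The \emph{depth} of $x \in W$ is the integer
\[
d(x) = \la \mu(x), \alpha_i \ra.
\]
Since $\mu(x)$ is dominant, for any root $\beta$ we have
\begin{equation}
\label{eqn:depth-roots}
\la \lambda, \beta \ra > 0 \quad \Rightarrow \quad \la \mu(x), \beta \ra \geq d(x).
\end{equation}
Assume that $d(x) \geq 1$, and choose $u \in \Wf$ such that $x(0) = u(\mu(x))$. The stabilizer of $\mu(x)$ in $\Wf$ is generated by the simple reflections it contains, so it is a subgroup of $W_\lambda$. Hence the elements
\[
\lambda_x := u(\lambda) \qquad \text{and} \qquad \pi(x) := t_{\lambda_x} x
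\]
do not depend on the choice of $u$. In other words, we have $\pi(u t_\mu u') = u t_{\mu + \lambda} u'$ for $u,u' \in \Wf$ and $\mu \in \bY$ dominant with $\la \mu, \alpha_i \ra \geq 1$.

\subsection{First properties}

\begin{lem}
\phantomsection
\label{lem:pi}
\begin{enumerate}
\item
\label{it:pi-1}
If $d(x) \geq 1$, then
\[
d(\pi(x)) = d(x) + m, \qquad \lambda_{\pi(x)} = \lambda_x, \qquad \ell(\pi(x)) = \ell(x) + l.
\]
Moreover $\pi$ is a bijection from the set of elements of depth $\geq 1$ to the set of elements of depth $\geq m+1$.
\item
\label{it:pi-2}
If $d(x) \geq 1$, then $\pi(x) \leq_\rL x$ and $\pi(x) \leq_\rR x$.
\item
\label{it:pi-3}
If $d(x) \geq 1$, and if $\nu \in \Wf \cdot \lambda$ satisfies $\ell(t_{-\nu} x) = \ell(x) - l$, then $\nu = \lambda_x$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $x$ have depth $\geq 1$, let $u$ be as in~\S\ref{ss:pi-def}, and let $\alpha \in \fR_+$. Applying~\eqref{eqn:depth-roots} to $\pm u^{-1}(\alpha)$ and using~\eqref{eqn:k-vertex}, we find that
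\begin{equation}
\label{eqn:signs}
\la \lambda_x, \alpha \ra > 0 \ \Rightarrow \ k_\alpha(x) \geq 0, \qquad \la \lambda_x, \alpha \ra < 0 \ \Rightarrow \ k_\alpha(x) < 0.
\end{equation}

\eqref{it:pi-1}
By~\eqref{eqn:signs} we have $|k_\alpha(x) + \la \lambda_x, \alpha \ra| = |k_\alpha(x)| + |\la \lambda_x, \alpha \ra|$ for all $\alpha \in \fR_+$. The formula for the length then follows from~\eqref{eqn:length}. The other claims are clear from the equality $\pi(x)(0) = u(\mu(x) + \lambda)$. The inverse of $\pi$ is $x \mapsto t_{-\lambda_x} x$.

\eqref{it:pi-2}
We have $\pi(x) = t_{\lambda_x} x = x t_{\nu}$ for some $\nu \in \Wf \cdot \lambda$. By~\eqref{it:pi-1} lengths add in both products, so Lemma~\ref{lem:weak} applies.

\eqref{it:pi-3}
For each $\alpha \in \fR_+$ we have
\[
|k_\alpha(x)| \leq |k_\alpha(x) - \la \nu, \alpha \ra| + |\la \nu, \alpha \ra|.
\]
By~\eqref{eqn:length}, our assumption says that all these inequalities are equalities. Hence $\la \nu, \alpha \ra$ lies weakly between $0$ and $k_\alpha(x)$. In view of~\eqref{eqn:signs}, we obtain that $\la \nu, \alpha \ra \cdot \la \lambda_x, \alpha \ra \geq 0$ for every root $\alpha$. A closed Weyl chamber containing $\nu + \lambda_x$ therefore contains both $\nu$ and $\lambda_x$. As a closed chamber meets each $\Wf$-orbit only once, this shows that $\nu = \lambda_x$.
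\end{proof}

\begin{lem}
\label{lem:pi-s}
Let $x \in W$ with $d(x) \geq 3$, and let $s \in S$. Then
\[
d(sx) \geq d(x) - 2 \qquad \text{and} \qquad \pi(sx) = s \pi(x).
\]
\end{lem}

\begin{proof}
Let $\bar{s} \in \Wf$ be the linear part of $s$. We have $(sx)(0) = \bar{s}(x(0) + \epsilon)$, where $\epsilon = 0$ if $s \in \Wf$ and $\epsilon = -\alpha_\circ^\vee$ if $s = s_0$. Since $\alpha_\circ$ is a long root, we have $|\la \epsilon, \beta \ra| \leq 2$ for every root $\beta$.

Let $u$ be as in~\S\ref{ss:pi-def}, and set $\eta = \mu(x) + u^{-1}(\epsilon)$. Choose $u' \in W_\lambda$ such that $\eta' := (u')^{-1}(\eta)$ satisfies $\la \eta', \alpha_j \ra \geq 0$ for all $j \neq i$. The root $u'(\alpha_i)$ is positive on $\lambda$, so~\eqref{eqn:depth-roots} gives
\[
\la \eta', \alpha_i \ra = \la \eta, u'(\alpha_i) \ra \geq d(x) - 2 \geq 1.
\]
Thus $\eta'$ is dominant, and $(sx)(0) = \bar{s} u u' (\eta')$. It follows that $\mu(sx) = \eta'$, which proves the inequality. It also follows that $\lambda_{sx} = \bar{s} u u'(\lambda) = \bar{s}(\lambda_x)$, so that $\pi(sx) = t_{\bar{s}(\lambda_x)} s x = s t_{\lambda_x} x = s \pi(x)$.
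\end{proof}

\subsection{A relation for the standard basis}
\label{ss:relation}

Let $\cH^+ \subset \cH$ be the span of the $T_x$ with $d(x) \geq 1$, and let
\[
\Pi : \cH^+ \to \cH^+
\]
be the $\cA$-linear map that sends $T_x$ to $T_{\pi(x)}$. From now on, $n$, $R$ and $z_0, \dots, z_n$ are as in Proposition~\ref{prop:integral} for our coweight $\lambda$.

\begin{prop}
\label{prop:relation}
For any $g \in \cH^+$ we have $\sum_{k=0}^n z_k \, \Pi^k(g) = 0$.
\end{prop}

\begin{proof}
By linearity we may assume that $g = T_x$. By Lemma~\ref{lem:pi}\eqref{it:pi-1} we then have $\Pi^k(g) = (T_{t_{\lambda_x}})^k \, T_x$ for all $k \geq 0$, and the claim follows from Proposition~\ref{prop:integral}.
\end{proof}

The coweight $\lambda_x$ varies with $x$, so $\Pi$ is not multiplication by a single element of $\cH$. It is the centrality of the $z_k$ that provides one relation valid on the whole of $\cH^+$.

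\section{Stabilization}
\label{sec:stab}

\subsection{The bar involution}

For $k \geq 0$ we set
\[
D_k = m + 2 + 2lk.
\]
Note that $D_k \geq \max(3, m+1)$, and that $D_k$ increases with $k$.

\begin{prop}
\label{prop:r-stab}
Let $k \geq 0$, and let $x,y \in W$ satisfy
\[
\ell(x) - \ell(y) \leq k, \qquad d(x) \geq D_k, \qquad d(y) \geq D_k.
\]
Then $r_{\pi(y),\pi(x)} = r_{y,x}$.
\end{prop}

\begin{proof}
We use induction on $k$. The map $\pi$ is injective and increases all lengths by $l$. So if $k = 0$, both sides are $1$ when $x = y$ and $0$ otherwise. Assume now that $k \geq 1$, and fix a reduced expression
\[
t_{\lambda_x} = \sigma_1 \cdots \sigma_l \qquad (\sigma_a \in S).
\]

Suppose first that $\lambda_y = \lambda_x$. Then $\pi(x) = \sigma_1 \cdots \sigma_l x$ and $\pi(y) = \sigma_1 \cdots \sigma_l y$, and lengths add in both products. Applying $l$ times the first case of~\eqref{eqn:r-recursion}, we obtain that $r_{\pi(y),\pi(x)} = r_{y,x}$.

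Suppose next that $\lambda_y \neq \lambda_x$. For $0 \leq a \leq l$ we set
\[
x_a = \sigma_a \cdots \sigma_1 x, \qquad y_a = \sigma_a \cdots \sigma_1 y.
\]
Repeated use of Lemma~\ref{lem:pi-s} shows that these elements have depth at least $D_k - 2l = D_{k-1}$, and that for $a \geq 1$ we have
\begin{equation}
\label{eqn:pi-steps}
\pi(x_a) = \sigma_a \pi(x_{a-1}), \qquad \pi(y_a) = \sigma_a \pi(y_{a-1}).
\end{equation}
Since $d(x) \geq m+1$, Lemma~\ref{lem:pi}\eqref{it:pi-1} shows that $x = \pi(x_l)$ and $\ell(x_l) = \ell(x) - l$. Hence $x_a < x_{a-1}$ for all $a \geq 1$. On the other hand, $\ell(y_l) \neq \ell(y) - l$ by Lemma~\ref{lem:pi}\eqref{it:pi-3}. Let $j$ be the smallest index such that $y_j > y_{j-1}$. Applying the first case of~\eqref{eqn:r-recursion} $j-1$ times, and then the second case, we get
\[
r_{y,x} = r_{y_j,x_j} - \xi_{\sigma_j} \, r_{y_{j-1},x_j}.
\]
By~\eqref{eqn:pi-steps}, and because $\pi$ increases all lengths by $l$, the same computation applies to the pair $(\pi(y), \pi(x))$. It gives
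\[
r_{\pi(y),\pi(x)} = r_{\pi(y_j),\pi(x_j)} - \xi_{\sigma_j} \, r_{\pi(y_{j-1}),\pi(x_j)}.
\]
Now $\ell(x_j) - \ell(y_j) \leq k-2$ and $\ell(x_j) - \ell(y_{j-1}) \leq k-1$. By induction, the right-hand sides of the last two displayed formulas are equal.
\end{proof}

\subsection{The Kazhdan--Lusztig basis}

For $K \geq 0$ and $x \in W$ we consider the truncation
\[
C_x^K = \sum_{\ell(y) \geq \ell(x) - K} p_{y,x} T_y,
\]
and we set
\[
N_K = D_K + K + 2|\fR_+|.
\]

\begin{prop}
\label{prop:C-stab}
If $d(x) \geq N_K$, then $C_x^K$ belongs to $\cH^+$, and $C_{\pi(x)}^K = \Pi(C_x^K)$.
\end{prop}

\begin{proof}
Consider the finite set
\[
Z = \{w \in W \mid d(w) \geq D_K \text{ and } \ell(x) - K \leq \ell(w) \leq \ell(x)\}.
\]
By Lemma~\ref{lem:bruhat}, any $w \leq x$ with $\ell(w) \geq \ell(x) - K$ belongs to $Z$. In particular we have $C_x^K \in \cH^+$. By the same lemma, any $w' \leq \pi(x)$ with $\ell(w') \geq \ell(\pi(x)) - K$ has depth at least $D_K + m$, and hence belongs to $\pi(Z)$ by Lemma~\ref{lem:pi}\eqref{it:pi-1}. It therefore suffices to prove that
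\[
p_{\pi(y),\pi(x)} = p_{y,x} \qquad \text{for all $y \in Z$.}
\]

We use descending induction on $\ell(y)$. If $\ell(y) = \ell(x)$, both sides are $1$ when $y = x$ and $0$ otherwise. If $\ell(y) < \ell(x)$, then~\eqref{eqn:p-recursion} and the preceding paragraph give
\begin{align*}
p_{y,x} - \overline{p_{y,x}} &= \sum_{\substack{w \in Z \\ \ell(w) > \ell(y)}} r_{y,w} \, \overline{p_{w,x}}, \\
p_{\pi(y),\pi(x)} - \overline{p_{\pi(y),\pi(x)}} &= \sum_{\substack{w \in Z \\ \ell(w) > \ell(y)}} r_{\pi(y),\pi(w)} \, \overline{p_{\pi(w),\pi(x)}}.
\end{align*}
The two sums agree term by term, by Proposition~\ref{prop:r-stab} (applied with $k = K$) and the induction hypothesis. Since $p_{y,x}$ and $p_{\pi(y),\pi(x)}$ both belong to $\cA_{<0}$, they are equal.
\end{proof}

\section{Translations preserve cells}
\label{sec:proof}

\subsection{A relation for the Kazhdan--Lusztig basis}

We now take
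\[
K = nl + R,
\]
where $n$ and $R$ are as in~\S\ref{ss:relation}. The integer $N_K$ then depends only on $\fR$ and $i$.

\begin{prop}
\label{prop:C-relation}
If $d(x) \geq N_K$, then
\[
C_x + \sum_{k=1}^n z_k \, C_{\pi^k(x)} \ \in \ \cH_{<\ell(x)}.
\]
\end{prop}

\begin{proof}
All the elements $\pi^k(x)$ have depth at least $N_K$, so Proposition~\ref{prop:C-stab} shows that $C^K_{\pi^k(x)} = \Pi^k(C_x^K)$ for all $k \geq 0$. Since $\ell(\pi^k(x)) = \ell(x) + kl$, this implies that
\[
C_{\pi^k(x)} - \Pi^k(C_x^K) \in \cH_{<\ell(x) + kl - K}.
\]
For $0 \leq k \leq n$ we have $z_k \in \cH_{\leq R}$ and $kl + R \leq K$. Hence
\[
z_k \, C_{\pi^k(x)} - z_k \, \Pi^k(C_x^K) \in \cH_{<\ell(x)}.
\]
We sum over $k$. By Proposition~\ref{prop:relation} the terms $z_k \, \Pi^k(C_x^K)$ add up to $0$, and $z_0 = 1$.
\end{proof}

\begin{ex}
In type $\widetilde{A}_1$ we have $S = \{s_0, s_1\}$, $t_\lambda = s_0 s_1$ and $n = 2$. Here $z_2 = 1$ and $z_1 = -z$, where
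\[
z = T_{s_0} T_{s_1} + T_{s_1}^{-1} T_{s_0}^{-1}.
\]
If $\varphi$ is constant and positive, a direct computation gives $z \, C_{\pi(x)} = C_{\pi^2(x)} + C_x$ whenever $d(x) \geq 1$. In this case the element of Proposition~\ref{prop:C-relation} is zero.
\end{ex}

\subsection{Proof of Theorem~\ref{thm:translation}}

Let $x \in W$ with $d(x) \geq N_K$. The basis element $C_x$ does not occur in any element of $\cH_{<\ell(x)}$. By Proposition~\ref{prop:C-relation}, there is therefore some $k \in \{1, \dots, n\}$ such that $C_x$ occurs in
\[
z_k \, C_{\pi^k(x)} = C_{\pi^k(x)} \, z_k.
\]
Thus $x \leq_\rL \pi^k(x)$ and $x \leq_\rR \pi^k(x)$. Together with Lemma~\ref{lem:pi}\eqref{it:pi-2}, this gives
\[
x \leq_\rL \pi^k(x) \leq_\rL \pi(x) \leq_\rL x,
\]
and likewise for $\leq_\rR$. Hence $x \sim_\rL \pi(x)$ and $x \sim_\rR \pi(x)$.

The theorem follows, with $N$ the largest of the integers $N_K$ obtained for $i = 1, \dots, r$. None of them depends on $\Gamma$ or on $\varphi$. \qed

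\section{Consequences}
\label{sec:consequences}

\subsection{Proof of Theorem~\ref{thm:shi}}

Let $N$ be as in Theorem~\ref{thm:translation}. We set $M = Nh$, and note that
\begin{equation}
\label{eqn:M-bound}
(N-1)(h-1) + 1 < M.
\end{equation}
Let $x,y \in W$ be such that $xA_0$ and $yA_0$ lie in the same region of $\cS_M$. By symmetry it suffices to prove that $x \leq_\rR y$.

Our assumption has two consequences. First, if $\alpha \in \fR_+$ and $|k_\alpha(x)| < M$, then $k_\alpha(y) = k_\alpha(x)$. Second, $xA_0$ and $yA_0$ lie in the same Weyl chamber, because $\cS_M$ contains the hyperplanes $H_{\alpha,0}$. Let $u \in \Wf$ be the element that sends the dominant chamber to this chamber. Then $x = u t_\mu u'$, where $\mu = \mu(x)$ and $u' \in \Wf$. Set
\[
I = \{j \mid \la \mu, \alpha_j \ra \geq N\}, \qquad \eta = u \Bigl( \sum_{j \in I} \lambda_j \Bigr),
\]
and for $c \in \Z_{\geq 0}$ let $x_c = t_{c\eta} x$. Repeated use of Theorem~\ref{thm:translation} shows that $x_c \sim_\rR x$ for all $c$.

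Let $\alpha \in \fR_+$. We distinguish three cases.
\begin{itemize}
\item
If $\la \eta, \alpha \ra = 0$, then up to sign $u^{-1}(\alpha)$ is a sum of at most $h-1$ simple roots $\alpha_j$ with $j \notin I$. Hence $|\la x(0), \alpha \ra| \leq (N-1)(h-1)$, and $|k_\alpha(x)| < M$ by~\eqref{eqn:k-vertex} and~\eqref{eqn:M-bound}. In this case we have $k_\alpha(y) = k_\alpha(x) = k_\alpha(x_c)$ for all $c$.
\item
If $\la \eta, \alpha \ra > 0$, then $\alpha$ is positive on our chamber, whose closure contains $\eta$. Hence $0 \leq k_\alpha(y) \leq k_\alpha(x_c)$ for $c \gg 0$.
\item
If $\la \eta, \alpha \ra < 0$, we similarly have $k_\alpha(x_c) \leq k_\alpha(y) < 0$ for $c \gg 0$.
\end{itemize}
For $c \gg 0$ we therefore have $\Inv(y) \subset \Inv(x_c)$, that is, $\ell(x_c) = \ell(y) + \ell(y^{-1} x_c)$. By Lemma~\ref{lem:weak} we conclude that $x \sim_\rR x_c \leq_\rR y$. \qed

\subsection{Proof of Corollary~\ref{cor:main}}

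Left cells are the inverses of right cells, and two-sided cells are unions of right cells. For $x \in W$, the region of $\cS_M$ that contains $xA_0$ is recorded by the set
\[
\Sigma(x) = \Inv(x) \cap \cS_M.
\]
By Theorem~\ref{thm:shi}, for every weight function the right cells are unions of fibers of the map $\Sigma$. This map takes finitely many values and does not depend on $\varphi$, which proves~\eqref{it:main-partitions}. It also proves~\eqref{it:main-finite}, since $\cS_M$ has $(Mh+1)^r$ regions; see~\cite{yoshinaga}.

For~\eqref{it:main-regular} we follow the argument of Gunnells~\cite{gunnells}, which uses a variant of the Brink--Howlett automaton~\cite{bh}. For a hyperplane $H = H_{\alpha,k}$, let $b(H)$ be the number of hyperplanes $H_{\alpha,k'}$ that lie strictly between $H$ and $A_0$. Then $H \in \cS_M$ iff $b(H) < M$. For $s \in S$, let $H_s \in \cS_M$ be the corresponding wall of $A_0$. We have $sx > x$ iff $H_s \notin \Sigma(x)$, and in this case
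\[
\Inv(sx) = \{H_s\} \cup s(\Inv(x)).
\]

Assume that $sx > x$, and let $H \in \Inv(x)$. A hyperplane $H'$ counted by $b(H)$ belongs to $\Inv(x)$, so it is different from $H_s$. It therefore separates $H$ from $sA_0$, which means that $s(H')$ separates $s(H)$ from $A_0$. This shows that $b(s(H)) \geq b(H)$, and hence that
\[
\Sigma(sx) = \bigl( \{H_s\} \cup s(\Sigma(x)) \bigr) \cap \cS_M.
\]
Thus a finite automaton which reads a word from right to left can decide whether this word is reduced, and if so compute the value of $\Sigma$ on the element it represents. Regular languages are stable under reversal and finite unions. So the reduced words of any union of fibers of $\Sigma$, or of the set of inverses of such a union, form a regular language. \qed

\subsection{Simple modules}

Finiteness has the following consequence for representations, valid for all weight functions and all specializations. Let $\bk$ be a field endowed with a ring homomorphism $\cA \to \bk$, and set $\cH_\bk = \bk \otimes_\cA \cH$. Given a left cell $\Lambda$, the \emph{cell module} $[\Lambda]$ is the quotient of the span in $\cH_\bk$ of the $C_x$ with $x \leq_\rL \Lambda$ by the span of those for which moreover $x \notin \Lambda$.

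\begin{cor}
Let $E$ be a simple $\cH_\bk$-module.
\begin{enumerate}
\item
\label{it:simple-1}
The module $E$ is a quotient of $[\Lambda]$ for some left cell $\Lambda$.
\item
\label{it:simple-2}
Among the two-sided cells that contain an element $x$ with $C_x E \neq 0$, there is a smallest one for $\leq_\rLR$.
\end{enumerate}
\end{cor}

\begin{proof}
\eqref{it:simple-1}
By Corollary~\ref{cor:main}\eqref{it:main-finite}, the left regular module $\cH_\bk$ has a finite filtration whose successive quotients are cell modules. Choose a surjection $\cH_\bk \to E$, and consider the first step of the filtration on which it is nonzero. This step surjects onto $E$, and the surjection factors through the corresponding cell module.

\eqref{it:simple-2}
The cells under consideration form a finite nonempty set. Let $\bc$ be a minimal element of this set, and let $\bc'$ be any element. Denote by $J$ and $J'$ the two-sided ideals spanned by the $C_x$ with $x \leq_\rLR \bc$ and $x \leq_\rLR \bc'$ respectively. Since $E$ is simple we have $JE = J'E = E$, so that $JJ'E = E$. As $JJ' \subset J \cap J'$, there exists $x$ such that $x \leq_\rLR \bc$, $x \leq_\rLR \bc'$ and $C_x E \neq 0$. By minimality we have $x \in \bc$, and therefore $\bc \leq_\rLR \bc'$.
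\end{proof}

\end{document}
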